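\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathbb R^2_+}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\sR}{\mathscr R}
\newcommand{\sF}{\mathsf F}
\newcommand{\sB}{\mathsf B}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Self-similar blow-up for generalized SQG with finite energy]{Stable self-similar blow-up with finite energy for generalized SQG at and near the SQG endpoint}
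\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stable, asymptotically self-similar blow-up solutions with finite energy for the full two-dimensional inviscid generalized surface quasi-geostrophic (gSQG) equation. On the half-plane, for $\alpha$ slightly below the SQG value $\frac12$, they arise from an open set of odd data that are real analytic up to the boundary. For SQG on the whole plane, they arise from data that are H\"older continuous across one line and analytic elsewhere. The singularity has two length scales. As $\alpha\to\frac12$ on the half-plane, the normal scaling exponent is asymptotic to $1/(1-2\alpha)$, the tangential one tends to $(3+\sqrt{33})/4$, and the H\"older exponent of the final boundary cusp tends to $2-\sqrt{33}/3$. The proof is a fixed-point argument and uses no computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

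This paper concerns finite-time singularities of the inviscid gSQG equation
\begin{equation}\label{gSQG}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=(-\partial_y\psi,\partial_x\psi),\qquad \psi=(-\Delta)^{\alpha-1}\theta .
\end{equation}
We work on $\HP=\{y>0\}$ and compute $\psi$ from the odd extension of $\theta$. The case $\alpha=\frac12$ is the SQG equation \cite{CMT}.

Hou, Qin, Sire and Wu \cite{HQSW} constructed self-similar profiles for two one-dimensional reductions of \eqref{gSQG}. The first reduction is exact, but its solutions have infinite energy. The second is a model for the half-plane, obtained by neglecting the dependence of $\theta$ on $y$. Their work raises two questions. Does the two-dimensional equation have self-similar singularities with finite energy? If so, does the half-plane model describe them? For $\alpha$ near $\frac12$ we construct such singularities, prove that they are stable, and find that their exponents differ from those predicted by the model.

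\subsection{Main results}
Write $\jb\xi=(1+|\xi|^2)^{1/2}$. Given $\delta_0,y_0>0$, let $\mathcal A$ be the Banach space of functions $\varphi(x,y)$ that are holomorphic in
\[
|\Im x|<\delta_0\jb{\Re x},\qquad |\Im y|<\delta_0(y_0+|\Re y|),
\]
odd in $x$, and real at real points, with norm $\sup(1+|x|+|y|)^4|\varphi|$. The notation $a\sim b$ means that $a/b$ tends to a positive constant, and $a\approx b$ means that $a/b$ lies between two positive constants.

\begin{theorem}[Stable two-scale blow-up]\label{main}
There are absolute constants $\eps_0,\delta_0,\kappa>0$ with the following property. Let
\[
0<\eps\le\eps_0,\qquad 0\le\gamma\le\eps,\qquad 2\alpha=1+\gamma-\eps .
\]
There exist $y_0>0$, a nonempty open set $\mathcal O\subset\mathcal A$, a profile $f_*$ with $f_*(0,0)=2$, and exponents
\[
\tilde c_x=\frac{3+\sqrt{33}}4+O(\eps),\qquad \tilde c_y=\frac{1+O(\eps)}{\eps},\qquad \beta=2-\frac{\sqrt{33}}3+O(\eps),
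\]
such that for each $\varphi\in\mathcal O$, equation \eqref{gSQG} on $\HP$ has a solution
\begin{equation}\label{ansatz}
\theta(x,y,t)=A(t)\,x\,y^\gamma f\Big(\frac{x}{L(t)},\frac{y}{\ell(t)},t\Big),\qquad 0\le t<T<\infty,
\end{equation}
with $\theta|_{t=0}=y^\gamma\varphi$ and the following properties.
\begin{enumerate}
\item The solution is classical, and real analytic in space, in $\HP$. Both $\theta$ and $u$ are continuous up to the boundary. The Lebesgue norms of $\theta$ are conserved, and $\sup_{t<T}\|u(t)\|_{L^2}<\infty$.
\item As $t\to T$, we have $L\sim(T-t)^{\tilde c_x}$, $\ell\sim(T-t)^{\tilde c_y}$ and $A\sim(T-t)^{-1-\eps\tilde c_y}$.
\item $\|f(t)-f_*\|_{L^\infty}\le C(T-t)^\kappa$.
\item $\|\partial_x\theta(t)\|_{L^\infty}\approx A\ell^\gamma\to\infty$, while $\partial_x\theta$ and $y\partial_y\theta$ stay bounded on compact subsets of $\overline{\HP}\setminus\{0\}$.
\item The boundary value of $y^{-\gamma}\theta$ has a limit $\Theta_T(x)$ as $t\to T$, and $\Theta_T(x)\sim\sgn(x)|x|^\beta$ as $x\to0$.
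\end{enumerate}
\end{theorem}

The cases $\gamma=0$ and $\gamma=\eps$ are of most interest.

\begin{corollary}[gSQG on $\HP$]\label{corHP}
Let $0<1-2\alpha\le\eps_0$. A nonempty open set of data in $\mathcal A$ gives finite-energy solutions that blow up in finite time, all with the same self-similar profile. They satisfy $\|\partial_x\theta(t)\|_{L^\infty}\approx(T-t)^{-2+O(1-2\alpha)}$ and $\theta(x,0,T)\sim\sgn(x)|x|^\beta$.
\end{corollary}

\begin{corollary}[SQG on $\R^2$]\label{corSQG}
Let $\alpha=\frac12$ and $0<\gamma\le\eps_0$. For $\varphi$ in a nonempty open subset of $\mathcal A$, the datum $\sgn(y)|y|^\gamma\varphi(x,|y|)$ gives a finite-energy weak solution on $\R^2$ that blows up in an asymptotically self-similar way. For $t<T$ it is classical off the $x$-axis, $\theta(t),u(t)\in C^\gamma_{\rm loc}(\R^2)$, and $\|\partial_x\theta(t)\|_{L^\infty}\approx(T-t)^{-1}$.
\end{corollary}

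\begin{remark}
We do not compute $\eps_0$. Stability is proved under analytic perturbations that are odd in $x$. Uniqueness is proved only in the analytic class used for the construction (Proposition \ref{fixed}). For $\frac14<\alpha<\frac12$ the half-plane problem is ill-posed in the natural weighted Lipschitz spaces \cite{Z}. The data in Corollary \ref{corSQG} are not Lipschitz, so that corollary does not settle the smooth-data problem for SQG.
\end{remark}

\subsection{Our contributions}
The first contribution is a new reduction, derived in Section \ref{sec2}. For $\alpha$ near $\frac12$, the velocity on the boundary is generated by about $1/\eps$ dyadic layers in $y$, and these layers move at different speeds. In the variable $Y=y^\eps$, after a change of time, the leading-order equation for $\Theta=y^{-\gamma}\theta$ is
\begin{equation}\label{layer}
\partial_t\Theta=\Big(\int_Y^\infty\Theta\dd Y'\Big)\partial_x\Theta .
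\end{equation}
It has a self-similar solution that depends on $(Y,t)$ only through $Y+T-t$ and is determined by a planar ODE. By comparison, the model in \cite{HQSW} formally tends to the Burgers equation as $\alpha\to\frac12$, which would give $\tilde c_x=\frac32$ and $\beta=\frac13$. The limits in Theorem \ref{main} are $2.186\ldots$ and $0.085\ldots$.

The second contribution, in Section \ref{sec3}, is the passage from \eqref{layer} to \eqref{gSQG}. The neglected terms are small, but they lose a derivative in the two-scale limit, as in the hydrostatic Euler equations \cite{Ren}. We construct one complex domain across whose boundary the rescaled flow points outward for all time, and use this to recover the derivative. Stability on the real domain follows from three explicit supersolutions.

\subsection{Related work}
Building on the patch singularity of \cite{KRYZ}, Zlato\v s \cite{Z} proved blow-up from smooth data on $\HP$ for $0<\alpha\le\frac14$. His argument is by contradiction and does not determine the singularity. Jeong, Kim and Yao \cite{JKY} proved well-posedness in the same range and asked for the regularity at the blow-up time. We know of no earlier published blow-up result from smooth data on $\HP$ with $\alpha>\frac14$, and of no earlier published self-similar blow-up for \eqref{gSQG} with finite energy. Self-similar corners for unbounded fronts with $\alpha>\frac78$ were constructed in \cite{GP}, which also surveys results with forcing.

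Castro and C\'ordoba \cite{CC} studied SQG solutions that are linear in one variable, which are governed by the De Gregorio equation. Elgindi and Jeong \cite{EJ} found H\"older self-similar profiles for that equation; see \cite{EGM} for stability. Corollary \ref{corSQG} is a finite-energy, two-dimensional counterpart of their result. Stable blow-up for similar reductions of other fluid equations is proved in \cite{CIL,CPT}.

Several ideas below come from earlier work. Using a small power of the distance as a variable, to reduce the Biot--Savart law to a one-sided integral, is due to \cite{EJ,E}. Dynamic rescaling with singularly weighted $L^\infty$ estimates along an outgoing flow follows \cite{CH}. Chen \cite{Chen} used a strongly anisotropic flow near a critical exponent to lift one-dimensional profiles to the Euler equations. Complex characteristics appear in \cite{BB}, and our norms are of the Cauchy--Kovalevskaya type in \cite{Nir}.

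Section \ref{sec2} contains the rescaling and the reduced profile, Section \ref{sec3} the fixed-point argument and the proofs of the main results, and the appendix the supersolutions.

\section{Generalized SQG on $\HP$ near $\alpha=\frac12$}\label{sec2}

Throughout, we set
\[
c=\frac{3+\sqrt{33}}4,\qquad m=2c+1,\qquad q=\frac2m .
\]
Then $m(c-2)=1$, $c-2>0.18$, and $q=m-5<\frac38$.

\subsection{Dynamic rescaling}
Let $\frac{c_0}{2\alpha}|\cdot|^{-2\alpha}$ be the kernel of $(-\Delta)^{\alpha-1}$, and put $c_1=c_0\int_\R(1+\xi^2)^{-1-\alpha}\dd\xi$. For even $F$ define
\[
P_a(\xi)=\frac{c_0}{c_1}\frac{a^{1+2\alpha}}{(\xi^2+a^2)^{1+\alpha}},\qquad
M_aF(z)=\frac1z\int_\R P_a(z-z')\,z'F(z')\dd z',
\]
and $M_0F=F$. The kernel $P_a$ has mass one, so $M_a1=1$. The half-plane Green function at horizontal distance $\xi$ is
\[
\frac{c_0}{2\alpha}\Big[\big(\xi^2+(y-y')^2\big)^{-\alpha}-\big(\xi^2+(y+y')^2\big)^{-\alpha}\Big]
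=c_1yy'\int_{-1}^1\frac{P_a(\xi)}{a^{1+2\alpha}}\dd\varsigma ,
\]
where $a^2=y^2+y'^2+2\varsigma yy'$. We use the variables
\[
z=\frac xL,\quad \eta=\frac y\ell=e^\rho,\quad Y=\eta^\eps,\quad \omega=1+Y,\quad \lambda=\frac\ell L,\quad
\frac{\mathrm ds}{\mathrm dt}=\frac{2c_1A\ell^\eps}{\eps}.
\]
From now on $D=z\partial_z$ and $\nabla=(D,\partial_\rho)$. Note that $\partial_\rho=\eps Y\partial_Y$. If $\theta$ has the form \eqref{ansatz} with $f$ even in $z$, then $\psi=\frac{\mathrm ds}{\mathrm dt}\,xy\,b$, where
\begin{equation}\label{BS}
b=\fB_\lambda f:=\int_0^\infty\frac12\int_{-1}^1\Big(\frac{\eta'}a\Big)^{1+2\alpha}(M_{\lambda a}f)(z,\eta')\dd\varsigma\dd Y',
\end{equation}
and now $a^2=\eta^2+\eta'^2+2\varsigma\eta\eta'$. Thus
\begin{equation}\label{vel}
u=\frac{\mathrm ds}{\mathrm dt}\,\big(-x(b+\partial_\rho b),\ y(b+Db)\big).
\end{equation}
Let $\partial_sL=-c_xL$, $\partial_s\ell=-c_y\ell$ and $\partial_sA=c_AA$. Equation \eqref{gSQG} becomes
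\begin{equation}\label{resc}
\partial_sf+V\cdot\nabla f+Uf=0,
\end{equation}
\[
V_1=c_x-b-\partial_\rho b,\qquad V_2=c_y+b+Db,\qquad U=c_A-b-\partial_\rho b+\gamma(b+Db).
\]
Write $b|_{Y=0}=b^{(0)}+b^{(2)}z^2+O(z^4)$. We choose
\begin{equation}\label{mod}
c_A=(1-\gamma)b^{(0)},\qquad c_x=b^{(0)}-\frac{1-3\gamma}{m}\,b^{(2)},\qquad c_y=c_x+\frac1\eps .
\end{equation}
The first two conditions preserve the normalization $f|_{Y=0}=2-mz^2+O(z^4)$. The third gives $\lambda=\lambda_0e^{-s/\eps}$. We always assume $0\le\lambda_0\le\eps^{4/\eps}$, so that
\begin{equation}\label{lam}
\lambda^{\eps/4}\le\eps e^{-s/4}.
\end{equation}
The value $\lambda_0=0$ is allowed in \eqref{resc}, and gives the equation solved by $f_*$.

\subsection{The reduced profile}
Let $If=\int_Y^\infty f\dd Y'$. The formal steady limit of \eqref{resc} as $\eps\to0$ is
\begin{equation}\label{prof}
(c-\bar b)D\bar f+Y\partial_Y\bar f+(2-\bar b)\bar f=0,\qquad \bar b=I\bar f .
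\end{equation}

\begin{lemma}\label{profile}
For some $\delta_0>0$ there are even functions $\sF,\sB$, holomorphic in $|\Im\zeta|<4\delta_0\jb{\Re\zeta}$, with $|\sF|\lesssim\jb\zeta^{-2/c}$ and $|\sB|\lesssim\jb\zeta^{-1/c}$, such that
\[
\bar f=\omega^{-2}\sF(z/\omega^c),\qquad \bar b=\omega^{-1}\sB(z/\omega^c)
\]
solve \eqref{prof}. Moreover,
\begin{equation}\label{taylor}
\bar f=2\omega^{-2}-m\,\omega^{-m-1}z^2+O(z^4),\qquad \bar b=2\omega^{-1}-\omega^{-m}z^2+O(z^4).
\end{equation}
For $z>0$ and $Y\ge0$ we have $0<\bar b<2$, $D\bar b<0$, $D\bar f<0$ and $\bar f+D\bar f>0$.
\end{lemma}

\begin{proof}
With $D=\zeta\partial_\zeta$, the relation $\bar f=-\partial_Y\bar b$ and equation \eqref{prof} become
\begin{equation}\label{ode}
D\sB=\frac{\sF-\sB}{c},\qquad D\sF=\frac{\sB-2}{c-\sB}\,\sF .
\end{equation}
The eigenvalues $k$ at the equilibrium $(2,2)$ solve $k(ck+1)(c-2)=2$. One is $2$ and the other is negative. The unstable manifold therefore gives a solution that is analytic in $\zeta^2$, with $\sB=2-\zeta^2+\cdots$ and $\sF=2-m\zeta^2+\cdots$.

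This solution enters the triangle $0<\sF<\sB<2$. It stays there, because $\sF$ solves a linear equation, $\sB$ decreases, and $D(\sF-\sB)<0$ when $\sF=\sB$. Both functions decrease, so they tend to the stable node $(0,0)$. Now $D\sF=(-2/c+O(\sB))\sF$ and $cD\sB+\sB=\sF$ give the decay rates on the real axis.

The orbit lies in a compact set on which the vector field is analytic. Hence the solution extends to a strip of fixed width in $\log\zeta$, and Gronwall's inequality preserves the decay rates there. Finally, $\sF+D\sF=(c-2)\sF/(c-\sB)>0$.
\end{proof}

We fix a sufficiently small $\delta_0$ and put
\[
N=1+|Y|+|z|^{1/c}.
\]
If $|\Im z|<2\delta_0\jb{\Re z}$ and $|\arg Y|$ is small, then $\bar f=O(N^{-2})$ and $\bar b=O(N^{-1})$. By Cauchy's estimates, these bounds persist under $\jb z\partial_z$ and $\omega\partial_Y$.

\section{Construction of blow-up by a fixed-point method}\label{sec3}

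We choose a small absolute constant $\delta\ll\delta_0$, then a small $\nu$, and finally $\eps_0\ll\nu$. Until Section \ref{physical}, implicit constants may depend on $\delta$, but not on $\nu,\eps,\gamma,\lambda$ or $s$.

\subsection{The complex domain and the invariant set $\cV$}
Let $h(\xi)=\jb\xi+\jb\xi^{1-1/(4c)}$ and $n(Y)=1+(1+|Y|^{1/4})^{-1}$. For $(z,\rho)\in\mathbb C^2$, with $Y=e^{\eps\rho}$, define
\[
\vt_1=\frac{|\Im z|}{\delta\,h(\Re z)},\qquad \vt_2=\frac{8\,|\Im\rho|}{\delta_0\,n(Y)},\qquad \Omega=\{\vt_1+\vt_2<1\},
\]
\[
d=\min(\tfrac12,1-\vt_1-\vt_2),\qquad d_1=\min(\tfrac12,1-\vt_1).
\]
All function spaces below consist of holomorphic functions that are even in $z$ and real at real points. A \emph{weight} is a positive function $v$ of $(|z|,|Y|)$ whose logarithm is uniformly Lipschitz in $(\log z,\rho)$. Set
\[
\|f\|_{k,v}=\sup_\Omega\ \frac{d^{1/2}}v\sum_{j\le k}|\nabla^jf|,\qquad k=0,1,2 .
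\]
We write $z_\flat=\min(|z|,1)$, $Y_\flat=\min(|Y|,1)$, $p=\jb z^{-1/(4c)}$, $R=|z|+|Y|^{1/4}$, and
\[
w=\Big(\frac R{1+R}\Big)^3N^{-3/2}\approx\big(z_\flat^3+Y_\flat^{3/4}\big)N^{-3/2}.
\]
We use four families of spaces.
\begin{itemize}
\item $E^k$ has norm $\|\cdot\|_{k,N^{-3/2}}$. It contains $\bar f$.
\item $X^k\subset E^k$ has norm $\|\cdot\|_{k,w}$. It is the space of perturbations.
\item $S^k$ is the space of stream functions $b=b_\partial(z)/\omega+b_\circ$, with norm
\[
\sup_{\vt_1<1}\frac{d_1^{1/2}}p\sum_{j\le k}|D^jb_\partial|+\|b_\circ\|_{k,Y_\flat N^{-1/4}} .
\]
Thus $b_\partial=b|_{Y=0}$. Since $p/|\omega|\lesssim N^{-1/4}$, the operator $\nabla$ maps $S^k$ to $S^{k-1}$.
\item $\cG^k$, for $k=1,2$, is the space of source terms. Put
\[
r_1=z_\flat N^{-1/4},\qquad r_2=Y_\flat^{1/4}N^{-1/4},\qquad \Lambda_j=r_1d_1^{-j}+r_2d^{-j},
\]
\[
\Gamma_0=1,\qquad\Gamma_1=1+\Lambda_{1/2},\qquad\Gamma_2=\Gamma_1d^{-1/2}+\Lambda_{3/2}.
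\]
The norm of $H\in\cG^k$ is $\sup_\Omega\sum_{j\le k}|\nabla^jH|/(w\,\Gamma_{j+2-k})$.
\end{itemize}
The functions $r_1$ and $r_2$ will bound from below the speed at which the flow leaves $\Omega$. Time-dependent functions are always assumed jointly continuous. The invariant set is
\[
\cV=\{g:\ \|g(s)\|_{X^2}\le\nu\ \text{ for all } s\ge0\}.
\]
It is complete for the distance $\sup_s\|\cdot\|_{X^1}$, since bounds on derivatives survive locally uniform limits.

\begin{lemma}\label{calc}
Let $v$ be a weight. Then $|\nabla^{k+1}f|\lesssim v\,d^{-3/2}\|f\|_{k,v}$. For $j<k$, $0<\tau\le\frac12$ and $\kappa>0$,
\begin{align}
|\nabla^jf|&\lesssim v\,\big(\tau^{-1/2}\|f\|_{k-1,v}+\tau^{1/2}\|f\|_{k,v}\big),\label{int1}\\
\|f\|_{k-1,v}&\le\kappa\|f\|_{k,v}+C_\kappa\sup_{\R^2}|f|/v .\label{int2}
\end{align}
The same statements hold for functions of $z$ alone, with $d_1$ in place of $d$. In particular, $\|H\|_{\cG^k}\lesssim\|H\|_{X^k}$ and $\|H\|_{\cG^k}\lesssim\|H\|_{k-1,wr_2}$.
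\end{lemma}

\begin{proof}
The function $d$ is Lipschitz in $(\log z,\rho)$. Cauchy's estimate on bidiscs of radius comparable to $d$ in these variables gives the first claim.

For $P\in\Omega$, let $P_\tau$ be obtained by multiplying $\Im z$ and $\Im\rho$ by $1-\tau$. This path has bounded speed in $(\log z,\rho)$, and $d(P_\tau)\ge\tau$. Hence
\[
|\nabla^jf(P)-\nabla^jf(P_\tau)|\lesssim\tau^{1/2}v\,\|f\|_{k,v},
\]
which proves \eqref{int1}.

For \eqref{int2}, take $\tau$ a small multiple of $\kappa^2$. Join $P_\tau$ to a real point by rotating $z$ to the nearest real half-axis and sending $\Im\rho$ to zero. This path has bounded length in $(\log z,\rho)$, and along it $v$ is constant and $d\ge\tau$. The two-constants theorem near the real point, followed by the three-circles theorem along the path, gives
\[
|\nabla^jf(P_\tau)|\le C_\tau v\,\big(\sup_{\R^2}|f|/v\big)^{\sigma}\|f\|_{k,v}^{1-\sigma}
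\]
for some $\sigma=\sigma(\tau)\in(0,1)$. Young's inequality finishes the proof.
\end{proof}

\subsection{Introducing the map $\sR$}
For a stream function $e$, define
\[
\cJ e=(e-e^{(0)})(\bar f+D\bar f)+\frac{e^{(2)}}mD\bar f,\qquad
\cJ'e=(e-e^{(0)})\bar f+\frac{e^{(2)}}mD\bar f .
\]
Put $f=\bar f+g$. Subtracting \eqref{prof} from \eqref{resc}, and using $c=\bar b^{(0)}-\bar b^{(2)}/m$, gives the equivalent equation
\begin{equation}\label{pert}
\partial_sg+V\cdot\nabla g+Ug-\cJ Ig=\cN_\lambda f .
\end{equation}
Here, with $b=\fB_\lambda f$ and $c_x$ as in \eqref{mod},
\[
\cN_\lambda f=\cJ(b-If+\partial_\rho b)-\gamma\cJ'(b+Db)-(c_x+b+Db)\,\partial_\rho\bar f .
\]
The operator $\cN_\lambda$ is linear in $f$.

Fix $g_{\rm in}\in X^2$. Given $g\in\cV$, compute $V$ and $U$ from $f=\bar f+g$. We define $\sR g$ to be the solution $G$ of
\begin{equation}\label{lin}
\partial_sG+V\cdot\nabla G+UG-\cJ IG=H
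\end{equation}
with $H=\cN_\lambda f$ and $G(0)=g_{\rm in}$. A fixed point of $\sR$ is a global solution of \eqref{pert}.

\subsection{Roadmap}
Section \ref{secB} shows that $\cN_\lambda$ has size $O(\eps)$. Section \ref{secC} shows that transport maps sources in $\cG^k$ to solutions in $X^k$, which recovers the lost derivative. The term $\cJ IG$ is not small. By \eqref{int2} it can be controlled by the values of $G$ at real points, and these are estimated in Section \ref{secL}. It then follows that $\sR$ preserves $\cV$ and contracts in $X^1$.

\subsection{Properties of $\fB_\lambda$ and $\cN_\lambda$}\label{secB}

\begin{proposition}\label{propB}
For $k=0,1,2$, the operators $I$ and $\fB_\lambda$ are uniformly bounded from $E^k$ to $S^k$. For $k=1,2$,
\begin{align*}
\|(\fB_0-I)f\|_{S^{k-1}}+\|\partial_\rho\fB_\lambda f\|_{S^{k-1}}&\lesssim\eps\|f\|_{E^k},\\
\|(\fB_\lambda-\fB_0)f\|_{S^{k-1}}&\lesssim\lambda^{\eps/4}\|f\|_{E^k}.
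\end{align*}
\end{proposition}

\begin{proof}
\emph{Step 1: the operators $M_a$.}
Let $|\arg a|\le\pi/4$, $(z,\rho)\in\Omega$ and $\xi_0=\Re z$. We define $M_aF(z,\rho)$ by integrating over the curve $z'=\xi+i\sigma h(\xi)$ that passes through $z$. On this curve $d$ is constant and the slope is at most $2\delta$, so $|P_a(z-z')|\lesssim P_{|a|}(\xi-\xi_0)$. Small translates of the curve remain in $\Omega$. By Cauchy's theorem, the integral is therefore the holomorphic continuation of $M_aF$ in $(z,\rho,a)$.

If $|a|\le4|z|$, we use $|z'/z|\lesssim1+|\xi-\xi_0|/|a|$. If $|a|>4|z|$, we move the contour to the real axis. As $F$ is even, we may then replace $P_a(z-\xi)$ by
\[
P_a(z-\xi)-P_a(\xi)=O\Big(\frac{|z|}{|a|+|\xi|}P_{|a|}(\xi-\xi_0)\Big).
\]
In both cases, since $1+2\alpha\ge\frac74$,
\begin{equation}\label{Mpt}
|M_aF(z,\rho)|\lesssim\int_\R\Big(1+\frac{|\xi-\xi_0|}{|a|}\Big)^{-7/4}|F(z',\rho)|\,\frac{\mathrm d\xi}{|a|}.
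\end{equation}
Because $3/(2c)<1$, the average of $N(\cdot,Y)^{-3/2}$ over any interval centered at $\xi_0$ is $\lesssim N(\xi_0,Y)^{-3/2}$. The same then holds for its convolution with any integrable, symmetric decreasing kernel. Thus $M_a$ is bounded on $E^0$.

Suppose that $|F|\le N^{-3/2}$ on $\Omega$. Cauchy's estimate in $z$ gives
\[
|F(z',\rho)-F(z,\rho)|\lesssim\Big(\frac{|z'-z|}d\Big)^{1/2}\big(N(z',Y)^{-3/2}+N(z,Y)^{-3/2}\big),
\]
and $|z'-z|\lesssim|a|+|\xi-\xi_0|$ on the contour. Applying \eqref{Mpt} to $F-F(z,\rho)$, we find $\|M_aF-F\|_{E^0}\lesssim|a|^{1/2}$.

By Cauchy's estimate in $a$, both bounds persist under powers of $a\partial_a$ when $|\arg a|\le\pi/8$. Scaling gives $DM_a=M_aD-a\partial_aM_a$. Hence, for $j\le3$ and $|\arg a|\le\pi/8$,
\begin{equation}\label{Mk}
\begin{aligned}
\|(a\partial_a)^jM_af\|_{E^k}&\lesssim\|f\|_{E^k},\\
\|(a\partial_a)^j(M_a-1)f\|_{E^{k-1}}&\lesssim\min(1,|a|)^{1/2}\|f\|_{E^k}\le|a|^{\eps/4}\|f\|_{E^k}.
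\end{aligned}
\end{equation}

\emph{Step 2: the main term.}
All integrals in $Y'$ are taken along the curve through $\rho$ on which $\Im\rho'/n(Y')$ is constant. On it $d$ is constant and $|\mathrm dY'|\approx\mathrm d|Y'|$. We claim that
\begin{equation}\label{Ibd}
\|IF\|_{S^k}\lesssim\|F\|_{k,N^{-5/4}} .
\end{equation}
The boundary value $b_\partial=\int_0^\infty F\dd Y'$ can be computed on the real axis, where $d=d_1$, and $\int_0^\infty N^{-5/4}\dd Y'\lesssim p$. For $|Y|\le1$ we have $b_\circ=Yb_\partial/\omega-\int_0^YF\dd Y'$. For $|Y|\ge1$ we bound $IF$ and $b_\partial/\omega$ separately. Together with $DI=ID$ and $\partial_\rho IF=-\eps YF$, this proves \eqref{Ibd}.

Set $I_\lambda f=I(M_{\lambda\eta}f)$. Since $|\lambda\eta|^{\eps/4}\le\lambda^{\eps/4}N^{1/4}$, estimates \eqref{Mk} and \eqref{Ibd} prove the proposition with $I_\lambda$ in place of $\fB_\lambda$.

\emph{Step 3: the remainder.}
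Put $\eta'=\mu\eta$ and $\hat a^2=\frac{1-\varsigma}2(1-\mu)^2+\frac{1+\varsigma}2(1+\mu)^2$. Then $(\fB_\lambda-I_\lambda)f$ equals
\[
\eps Y\int\mu^{\eps}\Big[\frac12\int_{-1}^1\Big(\frac\mu{\hat a}\Big)^{1+2\alpha}M_{\lambda\eta\hat a}\dd\varsigma-\mathbf 1_{|\mu|>1}M_{\lambda\eta\mu}\Big]f(z,\mu\eta)\,\frac{\mathrm d\mu}\mu .
\]
On the contour, $|\arg\mu|\le\delta_0\min(1,|\log|\mu||)$. So $(1-\mu)^2$, $(1+\mu)^2$ and $\hat a$ have arguments $O(\delta_0)$, and $|\hat a|^2\gtrsim|1-\mu|^2+(1+\varsigma)$. Locally in $(z,\rho)$ the $\mu$-contour may be held fixed. This shows that the expression is holomorphic and allows differentiation under the integral.

For $|\mu|\le2$, the coefficients in the bracket have total mass $\lesssim|\mu|^{1+2\alpha}\big|1-|\mu|\big|^{-1/2}$, and $N(z,Y')^{-3/2}\lesssim|\mu|^{-2\eps}N(z,Y)^{-3/2}$. For $|\mu|\ge2$ we have $\hat a/\mu=1+O(1/|\mu|)$. By \eqref{Mk}, the two terms in the bracket then cancel up to a factor $O(1/|\mu|)$. The $\mu$-integral converges uniformly, and
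\[
\|(\fB_\lambda-I_\lambda)f\|_{k,|Y|N^{-3/2}}\lesssim\eps\|f\|_{E^k}.
\]
Subtracting the case $\lambda=0$ replaces each $M$ by $M-1$. The second bound in \eqref{Mk} then gives an extra factor $\lambda^{\eps/4}|Y|^{1/4}$, with $k-1$ in place of $k$ on the left. Since $(|Y|+|Y|^{5/4})N^{-3/2}\lesssim Y_\flat N^{-1/4}$, the proof is complete.
\end{proof}

\begin{lemma}\label{lemN}
Let $k=1,2$. The operators $\cJ$ and $\cJ'$ are bounded from $S^{k-1}$ to $\cG^k$ and from $S^k$ to $X^k$. Moreover,
\[
\|\cN_\lambda f\|_{\cG^k}\lesssim\eps\|f\|_{E^k},\qquad
\|(\cN_\lambda-\cN_0)f\|_{\cG^1}\lesssim\lambda^{\eps/4}\|f\|_{E^2}.
\]
\end{lemma}

\begin{proof}
The part $e_\circ$ of $e$ is multiplied by a function that is $O(N^{-2})$ with its derivatives. Since $Y_\flat N^{-2}\lesssim wr_2$, Lemma \ref{calc} applies.

Now let $e=e_\partial/\omega$. By \eqref{taylor}, $\cJ e$ and $\cJ'e$ are $O(z^4)$ at $Y=0$. For $|z|\le\delta/2$ and $|Y|\le1$, they and their derivatives are therefore $O(|z|^4+|Y|)=O(w)$. Elsewhere $w\approx N^{-3/2}$, and we apply Lemma \ref{calc} to $e_\partial$. The resulting powers of $d_1^{-1}$ are allowed in $\cG^k$, because $d_1<\frac12$ forces $|z|\ge\delta$, and there $N^{-2}\lesssim wr_1$.

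The bounds for $\cN_\lambda$ follow from Proposition \ref{propB} and \eqref{lam}. For its last term, note that $\partial_\rho\bar f$ and its derivatives are $O(\eps Y_\flat N^{-2})$.
\end{proof}

\subsection{Properties of the complex characteristics}\label{secC}
In this subsection and the next, $V$ and $U$ are computed from some $g\in\cV$. Characteristics solve $\dot z=zV_1$, $\dot\rho=V_2$.

\begin{lemma}\label{char}
The characteristic that ends at $P\in\Omega$ at time $s$ lies in $\Omega$ during $[0,s]$. Along it $d$ is nonincreasing, and
\[
\int_0^s\Lambda_{1/2}\lesssim1,\qquad \int_0^s\Lambda_{3/2}\lesssim d(P)^{-1/2}.
\]
Moreover, $\mathfrak a:=\Re U+\dot w/w$ satisfies $\exp(-\int_{s'}^s\mathfrak a)\lesssim e^{-(s-s')/10}$ for $0\le s'\le s$.
\end{lemma}

\begin{proof}
Let $e=b-\bar b$. Proposition \ref{propB} gives $\|e\|_{S^1}+\|\partial_\rho b\|_{S^1}\lesssim\nu$ and $\|e\|_{S^2}\lesssim1$. In particular, $c_x=c+O(\nu)$ and
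\begin{equation}\label{close}
V_1=c-\bar b+O(\nu),\qquad U=2-\bar b+O(\nu),\qquad \eps V_2=1+O(\eps).
\end{equation}
On $\Omega$, the function $\bar b$ is within $C_0\delta+O(\eps)$ of $[0,2]$. Here and below, $C_0$ and $\kappa_1>0$ denote constants independent of $\delta$. Thus $|z|$, $|Y|$ and $R$ grow at exponential rate at least $\frac1{10}$.

Write
\[
V_1=c_x-\bar b(z,|Y|)+\mathcal E_1,\qquad V_2=c_y+(\bar b+D\bar b)(z,|Y|)+\mathcal E_2 .
\]
We apply \eqref{int1} with $\tau=\nu$ to $e_\partial$ and $e_\circ$. Since $e_\partial$ is real on the real axis, Cauchy's estimate gives an extra factor $\vt_1$ for the imaginary parts of $e_\partial$ and $De_\partial$. Hence
\[
|\mathcal E_i|\lesssim\nu^{1/2}p,\qquad|\Im\mathcal E_i|\lesssim\nu^{1/2}(p\vt_1+r_2).
\]

Expand $z\bar b(z,|Y|)$ about $\xi=\Re z$. The main part of $V_1$ contributes to $\dot\vt_1/\vt_1$ the quantity
\[
(c_x-\bar b)\Big(1-\frac{\xi h'}h\Big)-D\bar b ,
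\]
evaluated at $(\xi,|Y|)$, with error at most $C_0\delta^2/N$. Here $D\bar b\le0$ and $1-\xi h'/h\ge\jb\xi^{-1/(4c)}/(8c)$. The contribution of $\mathcal E_1$ to $\dot\vt_1$ is $O(\vt_1|\mathcal E_1|+|\Im\mathcal E_1|)$. For $\vt_2$, we use $-\dot n/n\ge\kappa_1r_2$ and $|\Im(\bar b+D\bar b)(z,|Y|)|\le C_0\delta\vt_1/N$. If $\delta$ and then $\nu$ are small, we obtain
\[
\dot\vt_1\ge\kappa_1p\vt_1-C\nu^{1/2}r_2,\qquad
\dot\vt_2\ge\kappa_1r_2\vt_2-\tfrac12\kappa_1p\vt_1-C\nu^{1/2}r_2 .
\]
Recall that $r_1,r_2\lesssim p$. It follows that $-\dot d\gtrsim r_2$ when $d<\frac12$, and $-\dot d_1\gtrsim r_1$ when $d_1<\frac12$. So backward characteristics cannot leave $\Omega$. Also $\int(r_1+r_2)\lesssim1$, by the exponential growth of $|z|$ and $|Y|$. These facts give both integral bounds.

Finally, $\dot N\le1.1(N-1)$, and so
\[
\mathfrak a\ge\Re(2-\bar b)+\frac{0.3}{1+R}-1.65\,\frac{N-1}N-C\nu .
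\]
This is at least $\frac1{10}$ when $R$ is sufficiently small or sufficiently large. A characteristic spends a bounded time in the remaining range of $R$, and there $\mathfrak a$ is bounded below.
\end{proof}

\begin{lemma}\label{transport}
For $k=1,2$, the solution of $\partial_sG+V\cdot\nabla G+UG=H$ satisfies
\[
\|G(s)\|_{X^k}\lesssim\|G(0)\|_{X^k}+\sup_{[0,s]}\|H\|_{\cG^k}.
\]
The same estimate holds from any initial time.
\end{lemma}

\begin{proof}
By Lemma \ref{char}, the method of characteristics defines a holomorphic solution on $\Omega$. It is even in $z$ and real at real points. Up to additive constants, $V$ and $U$ are bounded in $S^1$. Since $D$-derivatives vanish at $z=0$, Lemma \ref{calc} gives
\[
|\nabla V|+|\nabla U|\lesssim\Lambda_{1/2},\qquad |\nabla^2V|+|\nabla^2U|\lesssim\Lambda_{3/2}.
\]
Normalize the right-hand side of the claimed estimate to be $1$. Along a characteristic, $K_j=|\nabla^jG|/w$ obeys
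\begin{align*}
\dot K_0+\mathfrak aK_0&\lesssim\Gamma_{2-k},\\
\dot K_1+\mathfrak aK_1&\lesssim\Lambda_{1/2}(K_0+K_1)+\Gamma_{3-k},\\
\dot K_2+\mathfrak aK_2&\lesssim\Lambda_{1/2}K_2+\Lambda_{3/2}(K_0+K_1)+\Gamma_2\qquad(\text{if }k=2).
\end{align*}
Initially $K_j\lesssim1$ for $j<k$, and $K_k\lesssim d(P)^{-1/2}$. By Lemma \ref{char}, the integrals of $\Gamma_1$ and $\Gamma_2$ against $e^{-(s-s')/10}$ are $O(1)$ and $O(d(P)^{-1/2})$, respectively. Gronwall's inequality, applied to each line in turn, gives the same bounds for $K_j$ at time $s$.
\end{proof}

\subsection{Linear stability}\label{secL}

\begin{lemma}\label{real}
Suppose that on $[0,s_1]$ we have $\|G\|_{X^1}\le G_*$ and
\[
\partial_sG+(c-\bar b)DG+V_2\partial_\rho G+(2-\bar b)G-\cJ IG=H ,
\]
where $|G(0)|+|H|\le H_*w$ on $\{\vt_1+\vt_2\le\frac12\}$. Then for every $\kappa>0$, $|G|\le(C_\kappa H_*+\kappa G_*)\,w$ at real points. The constant $C_\kappa$ is independent of $s_1$.
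\end{lemma}

\begin{proof}
Call a quantity \emph{controlled} if it is at most $C_\kappa H_*+\kappa G_*$ for every $\kappa>0$. Let $\rho$ be real. For $F=F_0(Y)+F_2(Y)z^2+O(z^4)$, set $\Pi F=(F_0+F_2z^2)e^{-z^4}$. Define
\begin{equation}\label{wi}
w_0=\min(Y^{3/4},Y^{-3/2}),\quad w_2=\min(Y^{1/4},Y^{-3/2}),\quad w_3=\Big(\frac z{1+z}\Big)^3N^{-3/2}.
\end{equation}
If $|F|\le w$ for $\vt_1\le\frac12$, then
\[
|F_0|\lesssim w_0,\qquad|F_2|\lesssim w_2,\qquad|(1-\Pi)F|\lesssim w_3\quad(z>0).
\]
Indeed, Cauchy's estimates on the disc $|z|\le\delta Y_\flat^{1/4}$ give the first two bounds, and the third on half of that disc. For larger $z$, both $F$ and $\Pi F$ are $O(w_3)$. We apply this to $G$, $G(0)$ and $H$.

Below we use the comparison principle of Lemma \ref{comparison} with the supersolutions of Lemma \ref{weights}. These are strict supersolutions. They remain so if a term $O(\eps)Y\partial_Y+O(\eps)$ is added to the operator. We may therefore write $Y\partial_Y$ for $V_2\partial_\rho=(1+O(\eps))Y\partial_Y$ in the principal part of each equation.

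\emph{Step 1: the coefficient $G_0$.} By \eqref{taylor}, $\hat G_0=\omega^2G_0$ satisfies
\[
\partial_s\hat G_0+Y\partial_Y\hat G_0=-2\int_0^Y\hat G_0\,\omega^{-2}\dd Y'+\omega^2H_0 .
\]
Lemma \ref{weights}(a) gives $|G_0|\lesssim H_*w_0$. Cauchy's estimates give $|\partial_\rho^2G_i|\lesssim G_*w_i$ for $i=0,2$. By Taylor's formula, for $0<\tau\le1$,
\begin{equation}\label{landau}
\sup|\partial_\rho G_i|/w_i\lesssim\tau^{-1}\sup|G_i|/w_i+\tau G_* .
\end{equation}
So $|\partial_\rho G_0|/w_0$ is controlled.

\emph{Step 2: the coefficient $G_2$.} In the equation for $G_2$, the zeroth-order coefficient is $2(c-2/\omega)+2-2/\omega=m+1-6/\omega$. Since $m-5=q$, the function $\hat G_2=\omega^{m+1}G_2$ satisfies
\begin{align*}
\partial_s\hat G_2+Y\partial_Y\hat G_2+\frac q\omega\hat G_2
={}&2(\omega^{m-1}-1)\int_Y^\infty\hat G_2\,\omega^{-m-1}\dd Y'\\
&-2\int_0^Y\hat G_2\,\omega^{-m-1}\dd Y'+\omega^{m+1}\tilde H_2,
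\end{align*}
where
\[
\tilde H_2=H_2-(V_2)_2\,\partial_\rho G_0-\omega^{-m}G_0+3m\,\omega^{-m-1}\int_0^YG_0\dd Y' .
\]
The $z^2$-coefficient $(V_2)_2$ of $V_2$ is bounded. Thus $|\tilde H_2|/w_2$ is controlled, by Step 1. Lemma \ref{weights}(b) and \eqref{landau} show that $(|G_2|+|\partial_\rho G_2|)/w_2$ is controlled.

\emph{Step 3: the remainder $\tilde G=(1-\Pi)G$.} Write the equation as
\[
(\partial_s+Y\partial_Y+\mathcal K)G=H,\qquad \mathcal K=(c-\bar b)D+(V_2-\eps^{-1})\partial_\rho+2-\bar b-\cJ I .
\]
The projection $\Pi$ commutes with $\partial_s+Y\partial_Y$. Since $\tilde G=O(z^4)$, we have $\cJ I\tilde G=(\bar f+D\bar f)I\tilde G$ and $\Pi\mathcal K\tilde G=0$. Therefore
\[
(\partial_s+Y\partial_Y+\mathcal K)\tilde G=(1-\Pi)(H-\mathcal K\Pi G).
\]
By Steps 1 and 2, $N^{3/2}|\mathcal K\Pi G|$ is controlled for real $z$ and for complex $|z|\le\delta$. Hence the right-hand side divided by $w_3$ is controlled. Lemma \ref{weights}(c) shows that $|\tilde G|/w_3$ is controlled. Finally, $(w_0+z^2w_2)e^{-z^4}+w_3\lesssim w$.
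\end{proof}

\begin{proposition}\label{linear}
There is $\kappa_0\in(0,\frac14]$ such that, for $k=1,2$ and $\sigma\in\{0,\kappa_0\}$, equation \eqref{lin} has a unique solution bounded in $X^k$ on each interval $[0,s_1]$, and
\[
\sup_{[0,s_1]}e^{\sigma s}\|G\|_{X^k}\lesssim\|G(0)\|_{X^k}+\sup_{[0,s_1]}e^{\sigma s}\|H\|_{\cG^k},
\]
uniformly in $s_1$.
\end{proposition}

\begin{proof}
The operator $\cJ I$ is bounded on $X^k$. Lemma \ref{transport}, Duhamel's formula and Picard iteration give existence and uniqueness.

Let $\sigma=0$, and denote the two sides of the estimate by $G_*$ and $H_*$. Since $\cJ I$ maps $X^{k-1}$ to $\cG^k$, Lemma \ref{transport} gives $G_*\lesssim H_*+\sup_s\|G\|_{X^{k-1}}$. By \eqref{int2},
\[
G_*\lesssim H_*+\sup_s\sup_{\R^2}|G|/w .
\]
By \eqref{close}, Lemma \ref{real} applies with $C(H_*+\nu G_*)$ in place of $H_*$. Thus
\[
G_*\lesssim H_*+C_\kappa(H_*+\nu G_*)+\kappa G_* .
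\]
Choosing $\kappa$ and then $\nu$ small proves the estimate. For $\sigma=\kappa_0$, apply it to $e^{\kappa_0s}G$. The additional source $\kappa_0e^{\kappa_0s}G$ is absorbed if $\kappa_0$ is small.
\end{proof}

\subsection{Existence and convergence of the fixed point}

\begin{proposition}\label{fixed}
There is $\nu_0>0$ such that, if $\|g_{\rm in}\|_{X^2}\le\nu_0$, then \eqref{pert} has a unique solution $g\in\cV$ with $g(0)=g_{\rm in}$. There is a steady solution $f_*=\bar f+g_*$ of \eqref{resc} with $\lambda=0$, independent of $g_{\rm in}$ and $\lambda_0$, such that
\[
\|g_*\|_{X^2}\lesssim\eps,\qquad\|g(s)-g_*\|_{X^1}\lesssim e^{-\kappa_0s}.
\]
\end{proposition}

\begin{proof}
Proposition \ref{linear} and Lemma \ref{lemN} give
\begin{equation}\label{ball}
\sup_s\|\sR g\|_{X^2}\lesssim\|g_{\rm in}\|_{X^2}+\eps .
\end{equation}
So $\sR$ maps $\cV$ to itself when $\nu_0,\eps_0\ll\nu$.

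Let $g^1,g^2\in\cV$, and write $[\,\cdot\,]$ for the difference of the corresponding quantities. Then $[\sR g]$ solves \eqref{lin} with the coefficients of $g^1$ and with source
\[
H=-[V]\cdot\nabla\sR g^2-[U]\,\sR g^2+\cN_\lambda[g].
\]
By Proposition \ref{propB}, each of $[V]$ and $[U]$ is a constant plus an element of $S^0$, both of size $O(\|[g]\|_{X^1})$. Lemma \ref{calc} gives
\[
|[V]|+|[U]|\lesssim\Gamma_1\|[g]\|_{X^1},\qquad|\nabla[V]|+|\nabla[U]|\lesssim\Gamma_2\|[g]\|_{X^1}.
\]
The function $\sR g^2$ and its first derivatives are $O(\nu w)$, and its second derivatives are $O(\nu wd^{-1/2})$. Since $\Gamma_1d^{-1/2}\le\Gamma_2$, we obtain $\|H\|_{\cG^1}\lesssim\nu\|[g]\|_{X^1}$. By Proposition \ref{linear}, $\sR$ is a contraction for small $\nu$. It therefore has a unique fixed point.

Now let $g^1,g^2\in\cV$ solve \eqref{pert}, possibly with different data and different $\lambda_0$. The same computation applies to $[g]$, with additional terms that contain $\fB_\lambda-\fB_0$ applied to a bounded element of $E^2$. By Proposition \ref{propB}, Lemma \ref{lemN} and \eqref{lam}, these terms are $O(\eps e^{-s/4})$ in $\cG^1$. Proposition \ref{linear} with $\sigma=\kappa_0$ yields
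\begin{equation}\label{conv}
\|g^1(s)-g^2(s)\|_{X^1}\lesssim e^{-\kappa_0s}.
\end{equation}
Take for $g^1$ the solution with $g_{\rm in}=0$ and $\lambda_0=0$, and for $g^2$ its time translates. Then $g^1(s)$ converges exponentially to some $g_*$, and $\|g_*\|_{X^2}\lesssim\eps$ by \eqref{ball}. Integrating the equation over $[s,s+1]$ and letting $s\to\infty$ shows that $g_*$ is steady. By \eqref{conv}, every solution in $\cV$ has the same limit.
\end{proof}

\begin{remark}
When $\lambda=0$, equation \eqref{resc} closes on the line $z=0$. There it is the rescaled form of the infinite-energy reduction of \cite{CC,HQSW}, with $x$ and $y$ exchanged. So the core of the boundary singularity is governed by the first reduction of \cite{HQSW}, with a focusing profile.
\end{remark}

\subsection{Properties of the blow-up solution}\label{physical}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Initial data.} Fix $\lambda_0=\eps^{4/\eps}$. For small $y_0$ and large $K$, let
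\[
\varphi_*=x\,\bar f(x,\tilde Y)\,e^{-(x/K)^4-(y/K)^2},\qquad
\tilde Y=\lambda_0^{-\eps}\big[(y^2+y_0^2)^{\eps/2}-y_0^\eps\big].
\]
Put $Y_0=(y_0/\lambda_0)^\eps$. On the domain defining $\mathcal A$ we have $\Re(y^2+y_0^2)>0$, $|1+\tilde Y|\ge1-Y_0$ and $\arg(1+\tilde Y)=O(\eps)$. Hence $\varphi_*\in\mathcal A$.

Take $A=L=1$ and $\ell=\lambda_0$ at $s=0$. For $|\arg y|<\delta_0/2$ we have $|\tilde Y-Y|\lesssim\min(|Y|,Y_0)$. Thus $g_{\rm in}=\varphi_*/x-\bar f$ satisfies
\[
|g_{\rm in}|\lesssim Y_0^{1/4}w+N^{-2}\min\big(1,|x/K|^4+|y/K|^2\big)
\]
on a neighborhood of $\Omega$ of fixed width in $(\log z,\rho)$. The last term is $o(w)$ uniformly as $K\to\infty$. By Cauchy's estimates, we can choose $y_0$ and $K$ so that $\|g_{\rm in}\|_{X^2}\le\nu_0/2$.

For $\varphi$ near $\varphi_*$, define the initial values of $A$ and $L$ by
\[
\varphi(x,0)=Ax\big(2-mx^2/L^2+O(x^4)\big),
\]
and put $\ell=\lambda_0L$. The resulting change in $g_{\rm in}$ is $O(|z|^4+|\eta|)$ near the origin and $O((1+|x|+|y|)^{-4})$ at infinity, with constants that tend to zero as $\varphi\to\varphi_*$. Hence $\|g_{\rm in}\|_{X^2}\le\nu_0$ for all $\varphi$ in a neighborhood $\mathcal O$ of $\varphi_*$. Proposition \ref{fixed} provides $f$, and \eqref{mod} determines $A$, $L$, $\ell$ and $t(s)$.

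\emph{Proof of (2) and (3).} The parameters $c_x$ and $c_A$ converge exponentially to limits $c_x^*=c+O(\eps)$ and $c_A^*=2+O(\eps)$, which depend only on $f_*$. The logarithmic $s$-derivative of $\mathrm ds/\mathrm dt$ is $c_A-\eps c_y$. It converges exponentially to
\[
\sigma_*=c_A^*-1-\eps c_x^*=1+O(\eps).
\]
So $T=t(\infty)$ is finite and $T-t\sim e^{-\sigma_*s}$. This gives (2) and (3), with $\tilde c_x=c_x^*/\sigma_*$, $\tilde c_y=(c_x^*+1/\eps)/\sigma_*$ and $\kappa=\kappa_0/2$.

\emph{Proof of (1).} The field \eqref{vel} is divergence free. For $t<T$ it satisfies $|u_1|\le C(t)|x|$ and $|u_2|\le C(t)y$. Its flow is therefore an area-preserving diffeomorphism of $\HP$, and it transports $\theta$. So the Lebesgue norms are conserved. In particular, the integral defining $\psi$ converges absolutely and agrees with \eqref{BS}, and $\theta$ solves \eqref{gSQG}. Since $u$ is given by a multiplier of order $2\alpha-1\in(-1,0]$, we have $\|u\|_{L^2}\lesssim\|\theta\|_{L^1\cap L^2}$.

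At real points, $V$ and $U$ differ from their boundary values by $O(Y)$, and are Lipschitz in $\log|z|$. Hence backward characteristics converge to boundary characteristics as $Y\to0$. Since the datum is continuous up to $Y=0$, so are $f$, $\theta$ and $u$.

\emph{Proof of (4).} We have $\partial_x\theta=A\ell^\gamma\eta^\gamma(f+Df)$, with $\eta^\gamma\le N$ and $|f+Df|\lesssim N^{-3/2}$. At $(z,Y)=(0,1)$ we have $f+Df=\frac12+O(\nu)$. This proves the first claim. In the original space variables, $\Phi=\theta/(xy^\gamma)$ solves
\[
\partial_s\Phi=(b+\partial_\rho b)(\Phi+x\partial_x\Phi)-(b+Db)(\gamma\Phi+y\partial_y\Phi).
\]
The coefficients, and their derivatives by $x\partial_x$ and $y\partial_y$, are $O(N^{-1/4})$. Also $N\gtrsim e^{s/2}(|x|^{1/c}+y^\eps)$. Away from the origin, these quantities are therefore integrable in $s$, and late trajectories move little in $(\log|x|,\log y)$. By Gronwall's inequality, $\Phi$, $x\partial_x\Phi$ and $y\partial_y\Phi$ stay bounded on compact subsets of $\overline{\HP}\setminus\{0\}$. This proves (4). The equation also shows that $\Phi$ converges uniformly on these sets, so $\Theta_T$ exists.

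\emph{Proof of (5).} Follow the boundary trajectory with $z(s_0)=1$. Along it,
\[
\frac{\mathrm d}{\mathrm ds}\log x=-b_\partial,\qquad\frac{\mathrm d}{\mathrm ds}\log(x\Phi)=-\gamma(b_\partial+Db_\partial).
\]
Since $z\ge e^{(s-s_0)/10}$, both right-hand sides decay exponentially in $s-s_0$, uniformly in $s_0$. By Proposition \ref{fixed} and dominated convergence, their integrals over $[s_0,\infty)$ converge as $s_0\to\infty$. Also $f(1,0,s_0)\to f_*(1,0)>0$. The final position $x_T$ depends continuously on $s_0$, and we conclude that
\[
x_T\sim L(s_0)\sim e^{-c_x^*s_0},\qquad\Theta_T(x_T)\sim A(s_0)L(s_0)\sim e^{-(c_x^*-c_A^*)s_0}.
\]
This is (5), with $\beta=1-c_A^*/c_x^*=1-2/c+O(\eps)$. Note that $1-2/c=2-\sqrt{33}/3$.
\end{proof}

\begin{proof}[Proof of the corollaries]
Corollary \ref{corHP} is the case $\gamma=0$, $\eps=1-2\alpha$. For Corollary \ref{corSQG}, take $\eps=\gamma$, so that $A\ell^\gamma\sim(T-t)^{-1}$, and extend $\theta$ oddly in $y$. Both $\theta$ and $u$ are continuous across $y=0$, and $u_2$ vanishes there. So the extension is a weak solution on $\R^2$. For $t<T$, the bounds $f\in E^2$ and $b\in S^2$ show that the first spatial derivatives of $\theta$ and $u$ are locally $O(|y|^{\gamma-1})$. This gives the H\"older regularity.
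\end{proof}

\appendix
\section{Auxiliary supersolutions}

\begin{lemma}\label{comparison}
Let $\partial_sG+\mathcal XG+\mathfrak qG=\mathcal TG+H$ on $[0,s_1]$. Assume that $\mathcal X$ is a real vector field whose backward trajectories exist down to $s=0$, and that $|\mathcal TG|\le\mathcal T_+|G|$ for a positive linear operator $\mathcal T_+$. Suppose that $W>0$ is independent of $s$ and
\[
\mathcal T_+W+\kappa W\le\mathcal XW+\mathfrak qW\le CW .
\]
If $K=\sup|G|/W$ is finite, then $K\lesssim\sup|G(0)|/W+\sup|H|/W$, with a constant depending only on $\kappa>0$ and $C$.
\end{lemma}

\begin{proof}
Let $\mathfrak a=(\mathcal XW+\mathfrak qW)/W\in[\kappa,C]$ and $H_*=\sup|H|/W$. Along trajectories,
\[
\Big|\Big(\frac{\mathrm d}{\mathrm ds}+\mathfrak a\Big)\frac GW\Big|\le(\mathfrak a-\kappa)K+H_*\le\mathfrak a\Big[\Big(1-\frac\kappa C\Big)K+\frac{H_*}\kappa\Big].
\]
So $K$ is at most the larger of $\sup|G(0)|/W$ and the bracket.
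\end{proof}

\begin{lemma}\label{weights}
Let $w_0,w_2,w_3$ be as in \eqref{wi}. There are positive functions $W_i$ on $z,Y>0$, with $|DW_i|+|Y\partial_YW_i|\lesssim W_i$, such that the following hold.
\begin{enumerate}
\item[(a)] $W_0(Y)\approx\omega^2w_0$ and $YW_0'-2\int_0^YW_0\,\omega^{-2}\dd Y'\gtrsim W_0$.
\item[(b)] $W_2(Y)\approx\omega^{m+1}w_2$ and $YW_2'+q\omega^{-1}W_2-\mathcal T_+W_2\gtrsim W_2$, where
\[
\mathcal T_+W=2(\omega^{m-1}-1)\int_Y^\infty W\omega^{-m-1}\dd Y'+2\int_0^YW\omega^{-m-1}\dd Y' .
\]
\item[(c)] $W_3(z,Y)\approx w_3$ and $\mathcal LW_3\gtrsim W_3$, where
\[
\mathcal L=(c-\bar b)D+Y\partial_Y+2-\bar b-(\bar f+D\bar f)I .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $W_0=Y^{3/4}\omega^{-1/4}e^{KY/\omega}$. Then $YW_0'\ge(\frac12+KY/\omega^2)W_0$. The integral term is at most $C\min(Y,Y^{-1/2})W_0$, with $C$ independent of $K$. Outside a compact subset of $(0,\infty)$ this is at most $W_0/4$. On that subset it is absorbed by taking $K$ large.

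(b) First let $W=Y^{3/4}$ and $\tau=(m-1)Y/\omega$. The probability density proportional to $(1+Y')^{-m-1}$ on $(Y,\infty)$ has mean $Y(1+1/\tau)$. Also $1-\omega^{1-m}\le\min(1,\tau)$. By Jensen's inequality, the first term of $\mathcal T_+W$ is at most
\[
\frac q\omega\min(1,\tau)\Big(1+\frac1\tau\Big)^{3/4}W\le\frac{2q}\omega W .
\]
The second term is at most $qW$. Therefore
\[
YW'+\frac q\omega W-\mathcal T_+W\ge\Big(\frac34-2q\Big)W,
\]
and $\frac34-2q>0$.

Next let $\tilde W=Y^{1/4}+Y^{m-1/2}\approx\omega^{m+1}w_2$. Then $Y\tilde W'\ge\tilde W/4$, while $\mathcal T_+\tilde W$ is $O(Y)$ at zero and $O(Y^{m-3/2})$ at infinity. So $\tilde W$ is a strict supersolution outside a compact subset of $(0,\infty)$. Take $W_2=KY^{3/4}+\tilde W$ with $K$ large.

(c) Applying $D$ to \eqref{prof} shows that $Z=-D\bar f$ solves $\mathcal LZ=0$. By Lemma \ref{profile}, $0<Z\lesssim z_\flat^2N^{-2}$, and $Z\approx z^2$ on bounded sets. Hence
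\[
\mathcal L\Big(\frac{zZ}{1+z}\Big)=(c-\bar b)\frac{zZ}{(1+z)^2}
\]
is nonnegative, and it is $\gtrsim w_3$ on bounded sets. We also have $(c-\bar b)DN+Y\partial_YN\le N$ and $Iw_3=2Nw_3$. These give $\mathcal Lw_3\ge(\frac12-C/N)w_3$. Take $W_3=KzZ/(1+z)+w_3$ with $K$ large.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} C.~Bardos and S.~Benachour, Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\R^n$, \emph{Ann. Scuola Norm. Sup. Pisa} 4 (1977).
\bibitem{CC} A.~Castro and D.~C\'ordoba, Infinite energy solutions of the surface quasi-geostrophic equation, \emph{Adv. Math.} 225 (2010).
\bibitem{Chen} J.~Chen, Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity, I and II, arXiv:2605.15149 and arXiv:2605.15130.
\bibitem{CH} J.~Chen and T.~Y.~Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis, arXiv:2210.07191.
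\bibitem{CIL} C.~Collot, S.~Ibrahim and Q.~Lin, Stable singularity formation for the inviscid primitive equations, \emph{Ann. Inst. H. Poincar\'e C} 41 (2024).
\bibitem{CPT} C.~Collot, C.~Prange and J.~Tan, Stable self-similar singularity formation for infinite energy solutions of the incompressible porous medium equations, arXiv:2507.17381.
\bibitem{CMT} P.~Constantin, A.~J.~Majda and E.~Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994).
\bibitem{E} T.~M.~Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, \emph{Ann. of Math.} 194 (2021).
\bibitem{EGM} T.~M.~Elgindi, T.-E.~Ghoul and N.~Masmoudi, Stable self-similar blow-up for a family of nonlocal transport equations, \emph{Anal. PDE} 14 (2021).
\bibitem{EJ} T.~M.~Elgindi and I.-J.~Jeong, On the effects of advection and vortex stretching, \emph{Arch. Ration. Mech. Anal.} 235 (2020).
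\bibitem{GP} J.~G\'omez-Serrano and M.~Pasquariello, Self-similar solutions for the gSQG patch equations, arXiv:2610.32857.
\bibitem{HQSW} T.~Y.~Hou, X.~Qin, Y.~Sire and Y.~Wu, Self-similar blow-up profile for the one-dimensional reduction of generalized SQG with infinite energy, arXiv:2603.11301.
\bibitem{JKY} I.-J.~Jeong, J.~Kim and Y.~Yao, On well-posedness of $\alpha$-SQG equations in the half-plane, arXiv:2305.04300.
\bibitem{KRYZ} A.~Kiselev, L.~Ryzhik, Y.~Yao and A.~Zlato\v s, Finite time singularity for the modified SQG patch equation, \emph{Ann. of Math.} 184 (2016).
\bibitem{Nir} L.~Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem, \emph{J. Differential Geom.} 6 (1972).
\bibitem{Ren} M.~Renardy, Ill-posedness of the hydrostatic Euler and Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 194 (2009).
\bibitem{Z} A.~Zlato\v s, Local regularity and finite time singularity for the generalized SQG equation on the half-plane, \emph{Duke Math. J.} 174 (2025).
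\end{thebibliography}

\end{document}
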